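\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lm}[equation]{Lemma}
\newtheorem{prp}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\III}{\mathrm{III}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Tangency manifolds of curved mirrors \\ do not cancel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study chains of billiard reflections in $\R^d$, $d\ge3$, and show that the branching caused by grazing at one curved mirror cannot be undone by the other mirrors, apart from some classical cancellations. It follows that Ivrii's conjecture on periodic orbits, and with it Weyl's two-term law, holds in every bounded domain of $\R^d$, $d\ge3$, with real-analytic boundary. The same is true for $C^\infty$ boundaries that satisfy an explicit third order condition almost everywhere.
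\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to prove Ivrii's conjecture for all bounded domains in $\R^d$, $d\ge3$, with real-analytic boundary. Nothing is assumed about convexity, the number of boundary components, or the period. The proof also covers every $C^\infty$ boundary at almost every point of which the second fundamental form either vanishes, or is non-degenerate and prime to the cubic term of the Taylor expansion.

The problem comes from spectral theory. Weyl conjectured in 1913 that the eigenvalue counting function of the Laplacian has a second term proportional to the area of the boundary. Ivrii \cite{Ivr} proved this for smooth domains in which the periodic billiard trajectories have measure zero, and conjectured that every smooth Euclidean domain has this property. Weyl's conjecture is still listed as open in the recent survey \cite{Kre}.

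For arbitrary domains, progress has been made one period at a time. Period three was settled by Rychlik \cite{Ryc} in the plane and by Vorobets \cite{Vor} in all dimensions. Period four was settled in the plane by Glutsyuk and Kudryashov \cite{GK}. All periods were treated by Petkov and Stojanov \cite{PS} for Baire generic domains, and by Vasil'ev \cite{Vas} for \emph{convex} analytic domains; see also \cite{SV}. Glutsyuk \cite{Glu}, who regards piecewise analytic tables as the principal case, complexified the problem and excluded odd periods for a large class of planar algebraic tables. Weinreich \cite{Wei} treated generic planar algebraic tables.

There are also results pointing the other way. The analogous statement is false on the sphere and for projective billiards \cite{Fie}. Callis \cite{Cal} constructed planar orbits whose return map agrees with the identity to any prescribed finite order.

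Our starting point is the idea by which Sim\'anyi \cite{Sim} showed that singularity manifolds and non-hyperbolicity manifolds of hard ball systems never coincide. He assumes a coincidence, and restricts it to a rotating family of lines along which the data of the other collisions are frozen. He then continues this family analytically, ignoring physical obstructions, until a collision becomes tangential. There the assumed relation is visibly false.

An open set of periodic orbits also forces a coincidence. Each reflection has a square root singularity along the lines tangent to its mirror, while the identity map has none. So the tangency manifold of one reflection must be a singularity of another. We exclude this by continuing to grazing collisions. The mirrors need not have any analytic continuation, so the rotation of lines is carried out over a valued field (Lemma \ref{rotation}).

Several other ingredients are classical. They are the rank one conormals of tangent complexes, due to Cayley (see \cite[Ch.~4]{GKZ}), the unipotence of the billiard map at glancing rays \cite{Mel}, and Berger's theorem on caustics \cite{Ber}, of which we prove the formal version that we need. The use of inertia groups to separate covers is in the spirit of Ritt's work on composite polynomials.

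\begin{rem}
We do not prove Ivrii's conjecture in full. The method needs $d\ge3$. It also leaves out the $C^\infty$ boundaries that violate the above condition on a set of positive measure, for instance those containing a piece of a cylinder or of a sphere.
\end{rem}

What has to be shown is that, in a chain without obvious cancellations, the first reflection is not determined by the others. This is the content of the Theorem below.

\section{Formulation and Proof of the Theorem}

Let $d\ge3$, and extend the inner product bilinearly to $\C^d$. Let $X$ be the variety of lines in complex projective $d$-space, so $\dim X=2d-2$. Regarding a line $\ell$ as a plane in $\C^{d+1}$, we have $T^*_\ell X=\ell\otimes\ell^\perp$. A covector $p\otimes\omega$ of rank one is called \emph{focal}. Here the \emph{focus} $p$ is a point of $\ell$, and $\omega$ is a hyperplane containing $\ell$. For a point $x$ in a hyperplane $T$, the \emph{pencil} $(x,T)$ consists of the lines with $x\in\ell\subset T$. Clearly
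\begin{equation}\label{pencil}
p\otimes\omega\text{ vanishes on the pencil }(x,T)\iff p=x\text{ or }\omega=T.
\end{equation}

A hypersurface of $X$ is \emph{focal} if its conormals are. Along it we have $\omega(dp)=0$, so the foci fill a set of dimension at most $d-1$, to which the hyperplanes $\omega$ are tangent. The lines tangent to a non-flat hypersurface $M$ form a focal hypersurface $G_M$, with conormal $x\otimes T_xM$. The lines meeting a variety of codimension two form another one, which we call a \emph{Chow hypersurface}.

Formal objects may be defined over any field containing $\C$. We freely move their base points to generic points, enlarging the field. A \emph{germ} is a formal smooth hypersurface at a finite point, with non-isotropic normal. Write it as the graph of $\II+\III+\cdots$ over its tangent hyperplane, the terms being of degree $2,3,\dots$. The germ is \emph{curved} if $\II$ is non-degenerate. It is \emph{twisted} if, in addition, $\II$ and $\III$ have no common factor. Tangent lines with $\II=0$ are \emph{asymptotic}.

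\medskip

We describe families of trajectories by differential fields \cite{Kol}. Let $K\supset\C$ be a field with $2d-2$ commuting derivations, such as the fraction field of $\C[[u_1,\dots,u_{2d-2}]]$. A \emph{line of $K$} is a point $\ell\in X(K)$ whose coordinates have an invertible Jacobian matrix. Our differential fields will contain a line and be stable under differentiation with respect to its coordinates. It does not matter which of their lines is used. Embeddings respect these derivations. Any two extensions of a field can be placed in a common extension, independently if we wish.

A \emph{mirror} on $\ell$ is a curved germ $x$ over $K$, based on $\ell$ and transversal to it, which every derivation moves along itself. This means that the derivations act on its base point and Taylor coefficients by the chain rule. We also write $x$ for the base point. The reflection of $\ell$ in $x$ is again a line of $K$. The \emph{type} $J$ of $x$ is the Zariski closure over $\C$ of its base point and Taylor coefficients. We only use types that come from germs over $\C$, so the constants of the field $\C(J)$ are just $\C$.

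Let $Y_J(\ell)$ be the variety of germs in $J$ based on $\ell$. We shall use three facts.

\begin{enumerate}
\item[(F1)] The mirrors of type $J$ on $\ell$ are the generic points of $Y_J(\ell)$ over $\C(\ell)$. Indeed, the derivations fixing the base point kill $\C(J)$ and move the direction of $\ell$ freely.

\item[(F2)] If the base point lies on an irreducible algebraic hypersurface $M$ defined over $\C$, the type is \emph{algebraic} and is identified with $M$. The Galois group over $\C(\ell)$ then acts on $M\cap\ell$ as the full symmetric group \cite[Ch.~III, \S1]{ACGH}. Otherwise the type is \emph{transcendental}. Then $J$ dominates $\C^d$, and $Y_J(\ell)$ is geometrically irreducible by Bertini's theorem \cite[Th.~6.3]{Jou}. We call such a mirror $x$ \emph{free} over a field $L\ni\ell$ if it is generic in $Y_J(\ell)$ over $L$. In that case $L(x)$ is a regular extension of $L$.

\item[(F3)] Two mirrors on one line with the same base point are equal. Two mirrors on one line with different base points are algebraically independent over $\C$. Indeed, the derivations fixing the second point move the first one freely along its germ, and a differential field is linearly disjoint, over its constants, from the constants of any extension.
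\end{enumerate}

A \emph{chain} is a sequence $\ell_0,x_1,\ell_1,\dots,x_m,\ell_m$ in which the mirror $x_i$ reflects $\ell_{i-1}$ into $\ell_i$. Let $K_{a,b}$ be the field generated by $\ell_a,x_{a+1},\dots,x_b,\ell_b$. We assume one of the following:

\medskip

(a) all the mirrors are twisted;

\medskip

(b) each mirror is twisted or lies on an ellipsoid, and each algebraic type is the complexification of a compact real-analytic hypersurface.

\medskip

A \emph{syllable} is either a single mirror of transcendental type, or a maximal string of consecutive mirrors of one algebraic type. The chain is \emph{reduced} if $x_i\ne x_{i+1}$ for all $i$, and no ellipsoid occurs in two syllables of a string of mutually confocal ellipsoids. Subchains and reversals of reduced chains are reduced.

\begin{thm}\label{main}
Consider a reduced chain with $m\ge1$ satisfying {\rm(a)} or {\rm(b)}. If the type of $x_1$ is transcendental, then $x_1$ is free over $K_{1,m}$. If it is an algebraic hypersurface $M$, then the Galois group over $K_{1,m}$ acts as the full symmetric group on the points of $M\cap\ell_1$ other than $x_2$.
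\end{thm}

The proof is an induction on $m$. In the remainder of this section we prove its geometric part, which describes what happens to a hypersurface of $X$ near a grazing collision.

A \emph{path} is a sequence of reflections in germs of one type, with no point used twice in succession. It is \emph{regular} if all its reflections are transversal and take place at finite smooth points with non-isotropic normal.

\begin{df}
A \emph{crossing} of a curved germ $M$ is a smooth formal family $C$ of tangent lines of $M$, of codimension two in $X$, whose points of contact fill $M$. Two curved germs form a \emph{bitangent pair} if they have different base points and different tangent hyperplanes, and the line joining the base points is a non-asymptotic tangent of both.
\end{df}

By \eqref{pencil}, for a bitangent pair $A,M$ the family $G_A\cap G_M$ is a crossing of both germs.

\begin{lm}\label{crossing}
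Let $M$ be a curved germ, with point of contact $x$ and tangent hyperplane $T$.
\begin{enumerate}
\item[(i)] The conormal plane of a crossing contains $x\otimes T$ and at most one other focal direction $p\otimes\omega$. The latter has $p\ne x$ and $\omega\ne T$. It does not exist if the lines are asymptotic.
\item[(ii)] If $M$ is twisted, every algebraic hypersurface $G\not\supset G_M$ contains a crossing whose lines have contact of order $2$ or $3$ with $M$.
\item[(iii)] Let $A\not\supset M$ be a curved algebraic hypersurface, and suppose that $G_A$ contains a crossing $C$ of $M$. Then $A$ and $M$ form a bitangent pair along the generic line of $C$.
\end{enumerate}
\end{lm}

\begin{proof}
(i) If $x\otimes\omega$ is conormal to $C$, then $\omega(dx)=0$, so $\omega=T$. Dually, since $M$ is curved, $p\otimes T$ is conormal only for $p=x$. In a plane of rank one tensors all elements share a factor, so the conormal plane is not of this kind. As focal covectors are defined by quadratic equations, it has at most two focal directions.

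Consider the map from pairs (point of $M$, tangent line) to $X$. At an asymptotic line its differential has a kernel, namely sliding the point along the line. Its image then equals $TC$, which therefore contains the pencil $(x,T)$. Now use \eqref{pencil}.

(ii) The hypersurface $G$ cuts the pencil at a generic point of $M$ in a hypersurface. Follow one component of it as the point moves. If its generic line is not asymptotic, the above map is an immersion there. If it is asymptotic, then $\III\ne0$ on it, and the kernel is transversal to the family. In both cases we get a crossing.

(iii) Lift the generic point of $C$ to a point $(y,\omega)$ of the conormal variety of $A$, with $y\in\ell\subset\omega$. Then $y\otimes\omega$ is conormal to $C$. If $(y,\omega)$ moved with rank less than $d-1$, then $TC$ would contain the pencil $(y,\omega)$. By \eqref{pencil} we would have $y=x$ or $\omega=T$, and these do move with rank $d-1$. Thus $C$ is a crossing of $A$. Since $y\ne x$, the assertion follows from (i), applied to both germs.
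\end{proof}

Near a non-asymptotic tangent line of $M$, let $\tilde X$ be the space of lines with one of the two nearby points of $M$ marked. It is a double cover of $X$ branched along $G_M$. Let $\iota$ change the marked point. Let $r$ reflect the line at the marked point and then mark the other point of the new line. Then $\iota r\iota=r^{-1}$. The map $r$ fixes the tangent lines, and consecutive chords agree to first order, so $r$ is unipotent.

\begin{lm}\label{fold}
Let $C$ be a non-asymptotic crossing. Let $D\subset\tilde X$ be an irreducible formal hypersurface through $C$, different from the set of tangent lines. If $r^aD$ and $r^bD$ project to focal hypersurfaces for some $a\ne b$, then $rD=D$.
\end{lm}

\begin{proof}
The limiting conormal along $C$ of a focal branch is one of the focal directions of Lemma \ref{crossing}(i). Choose coordinates $(z,s,g)$ with $C=\{s=g=0\}$ in which this direction is $dg$. The branch is $g=\varphi(z,s)$, where $\varphi$ is a Puiseux series in $s$ with exponents greater than $1$.

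The polars at $p\otimes\omega$ of the $2\times2$ minors are the evaluations on the pencil $(p,\omega)$. The covector $ds$ does not vanish on the pencil belonging to $dg$. For $dg=x\otimes T$ this is because the points of contact fill $M$, and for the other direction it follows from \eqref{pencil}. So some minor $P$ has $P(dg,ds)\ne0$ along $C$.

If two such series differ by $c(z)s^\alpha+\cdots$, the corresponding values of $P(dg-d\varphi)$ differ by $-2\alpha c\,P(dg,ds)s^{\alpha-1}+\cdots\ne0$. Hence each focal direction carries at most one focal series. For $x\otimes T$ it describes $G_M$. The other one, being unique, has integer exponents. It describes a smooth hypersurface transversal to $G_M$, whose preimage in $\tilde X$ is irreducible.

Thus $r^aD=r^bD$. On each space of jets the unipotent map $r$ is a polynomial in $r^{b-a}$, and so $rD=D$.
\end{proof}

A model may help here. Let $G_M=\{h=0\}$, $h=w^2$, and $r(g,w)=(g+w,w)$, the other coordinates being unchanged. The $n$-th image of $\{g=0\}$ is $\{g^2=n^2h\}$, which touches $G_M$ along $C$. If it were focal, its foci would include the points of contact of $C$. These already fill $M$, so the image would be $G_M$ itself. It is here that $d\ge3$ is needed: in the plane $C$ is a point, and every covector is focal.

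The invariant case of Lemma \ref{fold} is dealt with by a formal version of Berger's theorem.

\begin{lm}\label{caustic}
Let $A,M$ be a bitangent pair. If the preimage $D\subset\tilde X$ of $G_A$ satisfies $rD=D$, then $A$ and $M$ are confocal quadrics.
\end{lm}

\begin{proof}
The points of $D$ are the pairs $x\in M$, $y\in A$ with $x\in\omega=T_yA$. We work at the generic point of $D$. Put $v=y-x$. Let $n$ be the unit normal and $W=dn$ the shape operator of $M$ at $x$. Let $\nu$ be a normal of $A$ at $y$, and $\eta$ its orthogonal projection to $T_xM$. Finally, let $V$ be the projection onto $T_xM$ along $v$.

The Jacobi field symplectically orthogonal to $G_A$ is a multiple of $\nu$ vanishing at $y$. After unfolding, the reflection keeps $\delta q$ and adds to $\delta v$ a multiple of $V^*WV\delta q$. The reflected hypersurface is focal, so $\nu$ is an eigenvector of $V^*WV$. This says that $WV\nu=\mu\eta$ for some $\mu$, that is,
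\begin{equation}\label{eigen}
\nu-\theta v=\mu W^{-1}\eta,\qquad \theta=\frac{\la\nu,n\ra}{\la v,n\ra}.
\end{equation}

First fix $x$ and move $y$. Then $\la v,\nu\ra=\la v,d\nu\ra=0$, so \eqref{eigen} gives
\[
\la\nu,\nu\ra=\mu\la W^{-1}\eta,\eta\ra,\qquad \la\nu,d\nu\ra=\mu\la W^{-1}\eta,d\eta\ra .
\]
Comparing these we get $d\mu=0$, so $\mu$ depends only on $x$. The vectors $\nu$ and $d\nu$ span $v^\perp$, and $n$ is not parallel to $v$. Hence $\theta\not\equiv0$.

Next fix $y$ and move $x$. The point $p=y-\nu/\theta$ satisfies $p-x=-(\mu/\theta)W^{-1}\eta$. Differentiating $\la p-x,n\ra=0$ and using $\la\eta,dx\ra=0$, we get $\la dp,n\ra=0$, whence $d\theta=0$. So we can normalize $\nu$, as a function of $y$, to make $\theta=1$.

Regard $\omega$ as the affine function with gradient $\nu$ that vanishes at $y$. On the space $x^*$ of affine functions vanishing at $x$, define the quadratic form
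\[
F_x=\la\nu,\nu\ra-\mu\la W^{-1}\eta,\eta\ra .
\]
By \eqref{eigen} its polar form satisfies $F_x(\omega,\omega')=\omega'(y)$ for all $\omega'\in x^*$, and the right side does not involve $x$. So, for a chord $xx'$ of $M$, every tangent hyperplane of $A$ containing the chord lies in the kernel of $F_x-F_{x'}$ on $x^*\cap x'^*$.

For a generic chord near the bitangent, these hyperplanes form a small smoothing of a non-degenerate quadratic singularity (two points if $d=3$). They therefore span $x^*\cap x'^*$. Hence $F_x=F_{x'}$ there, for generic $x,x'\in M$.

Take $d+1$ generic points of $M$ as a basis of the space of homogeneous coordinates. Their forms agree on the intersections, so they are restrictions of one quadratic form $F$. For a further generic $x$, the difference $F-F_x$ vanishes on three hyperplanes of $x^*$, so it is zero. Now $F$ vanishes on the tangent hyperplanes of $A$, and $F-\la\nu,\nu\ra$ vanishes on those of $M$. This is the definition of confocal quadrics.
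\end{proof}

Next we treat the crossings with contact of order three.

\begin{lm}\label{cusp}
Let $M$ be a twisted algebraic hypersurface. Let $G$ be an irreducible algebraic hypersurface, possibly $G_M$, containing an asymptotic crossing $C$. For every $n\ge1$ there is a regular path of length $n$ on $M$ that carries $G$ to a hypersurface which is not focal.
\end{lm}

\begin{proof}
Take the generic line of a branch of $G$ through $C$, and measure sizes by the order of vanishing along $C$. The line meets $M$ at three points near the point of contact, with parameters $\tau_1,\tau_2,\tau_3$. They are not all equal. Put $\delta=\max|\tau_i-\tau_j|$.

Let $f(t)$ be the equation of $M$ restricted to the line. A reflection at a simple root $\tau_2$ replaces it by
\[
f(t)-2f'(\tau_2)(t-\tau_2)\bigl(1+O(t-\tau_2)\bigr).
\]
The two new roots differ from $\tau_2$. Up to $o(\delta^2)$, their discriminant is
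\[
\Delta_2=(\tau_1-\tau_3)^2+8(\tau_1-\tau_2)(\tau_3-\tau_2).
\]
If $\tau_1=\tau_3$, this has size $\delta^2$.

If the roots are distinct, one of $\Delta_2$ and the analogous $\Delta_3$ has size $\delta^2$. Indeed, for $\tau_1=0$ we have $\Delta_2-\Delta_3=7(\tau_2^2-\tau_3^2)$, while $\Delta_2$ equals $\tau_2^2$ for $\tau_3=\tau_2$ and $17\tau_2^2$ for $\tau_3=-\tau_2$. So we can always continue the path, avoiding the last point used, in such a way that the three nearby roots are distinct.

The final branch still contains $C$. If it were focal, then by Lemma \ref{crossing}(i) its foci would tend to the points of contact of $C$. They would then fill $M$, and the line would be tangent to $M$ at a nearby point. This has been excluded.
\end{proof}

An ellipsoid is not twisted, and needs a separate argument.

\begin{lm}\label{ellipsoid}
Let $M$ be an ellipsoid. Let $A,B\ne M$ be algebraic hypersurfaces, each twisted or an ellipsoid. If a regular path of length $k\ge1$ on $M$ carries $G_A$ to $G_B$, then $A=B$ and $A$ is confocal with $M$.
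\end{lm}

\begin{proof}
Now $\tilde X$ is birational to $M\times M$, and $r$ is a birational map. Some component $D$ of the preimage of $G_A$ has $r^kD$ lying over $G_B$.

If $G_A$ contains a crossing of $M$, then $D$ passes through it, and Lemmas \ref{crossing}(iii), \ref{fold} and \ref{caustic} finish the proof. This happens if $A$ is twisted, by parts (ii) and (iii) of Lemma \ref{crossing} with the roles of $A$ and $M$ exchanged. The same applies to $B$. So assume that $A$ and $B$ are ellipsoids and that there are no such crossings.

Then $G_A$ meets a generic tangent pencil of $M$ only in lines contained in $M$. Hence every line in $M$ is tangent to $A$. (For $d=3$ the two rulings are complex conjugate, and $A$ is real.) Thus $A$ cuts $M$ in a double hyperplane section. In homogeneous coordinates, write $M$ as $(x,x)=0$ and $A$ as $(x,x)+\varphi(x)^2=0$, where $\varphi=(e,\cdot)$. The chord $xy$ of $M$ is tangent to $A$ when
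\begin{equation}\label{chords}
(x,y)+2\varphi(x)\varphi(y)=0 .
\end{equation}
For fixed $x$ this is the section by the polar hyperplane of $x'=x+2\varphi(x)e$. Since $A$ is non-singular, $(x',x')=4\varphi(x)^2(1+(e,e))$ does not vanish identically. So \eqref{chords} is irreducible, and $\iota D=D$. Likewise $\iota r^kD=r^kD$. Together these give $r^{2k}D=D$.

Let $I$ be the set of points of the projective quadric $M$ whose normal is isotropic. The reflection, as a projective map, is regular at all other points.

\emph{Case A. The section $M\cap\{\varphi=0\}$ is not contained in $I$.} Work in local coordinates at a generic point of the section outside $I$. Take a short chord in $D$ from $x_0$ to $x_0+u$, in a generic direction. The next reflection points are $x_j=x_0+ju+o(u)$. Equation \eqref{chords} reads $\II(u)\sim c\,\varphi(x_0)\varphi(x_1)$ with $c\ne0$. Invariance gives $\varphi(x_j)\varphi(x_{j+1})\sim\varphi(x_0)\varphi(x_1)$ for all multiples $j$ of $2k$. This is impossible, because to leading order the left side is a non-constant quadratic polynomial in $j$.

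\emph{Case B. The section is contained in $I$.} Write $M$ as $\la Hx,x\ra=1$. Then $\la Hx,Hx\ra-\mu(\la Hx,x\ra-1)=\varphi\varphi'$ for a number $\mu$ and an affine function $\varphi'$. Comparing ranks, we see that $\mu$ is an eigenvalue of $H$ of multiplicity at least $d-1$. If $M$ is a sphere, then $\varphi$ is constant and $A$ is a concentric sphere. This is confocal, and $G_A$ is invariant.

Otherwise $M$ is an ellipsoid of revolution and $\varphi$ depends only on the axial coordinate. On a meridian ellipse, $\varphi$ vanishes at two points with isotropic tangents. Parametrize the ellipse rationally by $\tau$, with these points at $0$ and $\infty$. Then \eqref{chords} becomes $\tau_1=\kappa^{\pm1}\tau_0$, where $\kappa\ne0,1$. Also $\kappa\ne-1$, since $(x',x')\not\equiv0$.

In isotropic coordinates the reflection law says that the slopes of two consecutive chords have as their product the square of the slope of the tangent. As $\tau\to0$ this gives $(\tau_0+\tau_1)(\tau_1+\tau_2)\sim4\tau_1^2$. Hence $s=(\tau_1+\tau_0)/(\tau_1-\tau_0)$ increases by $1$ at each step. On $D$ it takes only the values $\pm s_0$, where $s_0\ne0,\pm1$. Starting from a value with $\operatorname{Re}s\ge0$ we obtain regular iterates with infinitely many values of $s$. This contradicts $r^{2k}D=D$.
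\end{proof}

\section{Finishing the proof of the Theorem}

For $m=1$ the Theorem is (F1)--(F2). Let $m\ge2$, and assume it for shorter chains. Applying it one mirror at a time gives the following statement for such chains.

\medskip

$(*)$ All paths of the same length and type as an end syllable, issued from the same line, are conjugate over the field of the remaining mirrors. (For a transcendental type we mean free mirrors.) Moreover, the field of the syllable is linearly disjoint from that field over the field of their common line.

\medskip

We first finish the proof when $x_1$ is algebraic, and then when it is transcendental.

Under assumption (b) we need an invariant that keeps us away from Chow hypersurfaces. Parametrized lines $a+tb$ with $\la b,b\ra=1$ form a contact manifold with the form $\la b,da\ra$, which reflections preserve. Call an algebraic hypersurface of non-isotropic lines \emph{elementary} if its general characteristic curves lift to algebraic curves tangent to the contact structure. Regular reflections in algebraic mirrors preserve this property and its negation.

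Chow hypersurfaces are elementary. On a lifted characteristic, either $a$ is fixed and $b$ runs along a plane conic, or $b$ is fixed and $a$ runs along a line.

On the other hand, $G_A$ is not elementary if $A$ is an algebraic type as in (b). Its lifted characteristics are $a=\gamma(s)-s\gamma'(s)$, $b=\gamma'(s)$, where $\gamma$ is a geodesic of $A$. Since $da=-s\,db$, an algebraic lift would make $\gamma$ an algebraic function of $s$. A bounded real algebraic function has derivative tending to zero, so it cannot have unit speed.

\begin{df}
An irreducible algebraic hypersurface $G\subset X$ is \emph{harmless} if, under (a), it is not focal. Under (b), it is harmless if it is not elementary and differs from $G_A$ for every algebraic type $A$ of the chain.
\end{df}

The cover of $X$ formed by the points of an algebraic hypersurface $M$ branches only along $G_M$ and along Chow hypersurfaces. So for the types of our chain it is unbranched along harmless hypersurfaces.

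\begin{prp}\label{propagation}
Fix the type and the length $n$ of a syllable. Suppose that $G$ is harmless, or that $G=G_A$ for a different algebraic type $A$ of the chain. Then along $G$ there is a regular path of this type and length whose last line is generic in $X$ or generic in a harmless hypersurface. The only exception occurs when the type is an ellipsoid confocal with $A$, and then the path returns to $G_A$.
\end{prp}

\begin{proof}
\emph{A twisted algebraic type $M$.} Take a crossing in $G$, by Lemma \ref{crossing}(ii). If it is asymptotic, use Lemma \ref{cusp}. Otherwise take a branch $D$ over $G$ and apply Lemma \ref{fold}. If $G$ is harmless, then either one of $r^{\pm n}D$ is not focal, or $rD=D$ and the path returns to $G$. If $G=G_A$, then $r^nD$ is not focal, by Lemmas \ref{crossing}(iii), \ref{fold} and \ref{caustic}.

\emph{An ellipsoid $M$.} We are in case (b). No Chow hypersurface can arise, so all reflections take place at generic points of $M$. None of them is tangential, since $G\ne G_M$. Thus both paths of length $n$ are regular. If neither ends in a harmless hypersurface, together they form a path of length $2n$ as in Lemma \ref{ellipsoid}. Then $G=G_A$ with $A$ confocal, since reflections in $M$ preserve tangency to confocal quadrics.

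\emph{A transcendental type.} Let $M$ be its generic germ. Take a component of the family of lines of $G$ through the generic point of $M$. It is not the tangent pencil, because $M$ is not algebraic. It meets that pencil in a crossing $C$, as in Lemma \ref{crossing}(ii).

If the reflected line is not generic in $X$, it is generic in an algebraic hypersurface $G'\supset C$. If $G'\ne G$, then $C$ is part of an algebraic variety defined over $\C$. By Lemma \ref{crossing}(i) the point of contact is an algebraic function on it, and $M$ would be algebraic. So $G'=G$. This is impossible for $G=G_A$, again by Lemmas \ref{crossing}(iii), \ref{fold} and \ref{caustic}.
\end{proof}

\begin{proof}[Proof of the Theorem when $x_1$ is algebraic]
Put $L=K_{1,m-1}$. By induction the assertion holds over $L$, and so does the corresponding assertion for $x_m$. If $x_m$ is transcendental, then $L(x_m)$ is a regular extension of $L$, and the Galois group does not change. If $m=2$ and the two types agree, we use (F2).

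In the remaining case each end of the chain gives a Galois extension of $L$ whose group is a full symmetric group. We may assume that both groups are non-trivial. It is enough to show that the extensions are linearly disjoint. Every non-trivial quotient of a symmetric group maps onto its sign quotient. So it is enough to show that the product $\Delta_1\Delta_m$ of the two discriminants is not a square in $L$.

We construct a discrete valuation of $L$ for which $\Delta_m$ has odd order, working backwards from $\ell_{m-1}$. Let $A$ be the type of $x_m$. Start with the order of vanishing along $G_A$ on $\C(\ell_{m-1})$. If $x_{m-1}$ also has type $A$, then $A$ is twisted, and we cross the rest of this syllable by Lemma \ref{cusp}. We cross the other syllables by Proposition \ref{propagation}.

At each stage, a regular path defines an unramified extension of the valuation from the field of the current line to the field of the syllable. By $(*)$ it does not matter which path is used. Again by $(*)$, this extension combines with the valuation already constructed, without ramification. Once the valuation is trivial on the field of the current line, we extend it trivially to all later syllables.

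At the end $\Delta_m$ still has odd order. On $\C(\ell_1)$ the valuation is trivial, or belongs to a harmless hypersurface, or belongs to $G_A$. The last possibility arises only if all the syllables crossed were confocal with $A$. Then $x_1$ is not of type $A$, because the chain is reduced. In every case the points of $M\cap\ell_1$ are unramified, so $\Delta_1$ has even order.
\end{proof}

\medskip

We turn to a transcendental type $J$. Its tangent lines are Zariski dense in $X$. Otherwise they would lie in an algebraic focal hypersurface, and the foci of that hypersurface would make $J$ algebraic.

Let $L$ be an algebraically closed field containing a line $\ell$. Let $A$ be a germ in $J$ tangent to $\ell$, and generic over $L$ among such germs. Let $k$ be the algebraic closure of $L(A)$. Choose formal coordinates $h,u_2,\dots,u_{2d-2}$ on $X$ at $\ell$, defined over the algebraic closure $k_0$ of $\C(\ell,A)$, such that $G_A=\{h=0\}$. Taylor expansion embeds $L$ in $k[[h,u]]$. Put $w=\sqrt h$. The two intersections of the moving line with $A$ are mirrors $y_\pm$ of type $J$ over $k[[w,u]]$. They are exchanged by the involution $\tau\colon w\mapsto-w$.

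The mirrors $y_\pm$ are free and independent over $L$. Indeed, by (F3) this is true over the algebraic closure $L_0$ of $\C(\ell)$. A finite dimensional $L_0$-space of series in $k_0[[w,u]]$ has a basis whose initial forms are linearly independent over $L_0$. These forms stay independent over $L$, because $k_0$ and $L$ are linearly disjoint over $L_0$.

We call any embedding of this shape an \emph{expansion}. Precisely, an expansion embeds a field containing $L(y_+,y_-)$ in the fraction field of some ring $R=k[[w,u]]$. The field $L$ goes into $k[[w^2,u]]$, and $(w^2,u)$ are coordinates for the lines of $L$. The mirrors $y_\pm$ are the intersections of $\ell$ with a germ to which $\ell$ is simply tangent when $w=0$.

The next lemma adapts Sim\'anyi's rotating family of lines.

\begin{lm}\label{rotation}
Let an expansion of a field $K$ be given. Let $x$ be a mirror, in an extension of $K$, on a line $\ell'$ of $L$. Assume one of the following:
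\begin{enumerate}
\item[(i)] at the origin, $d(w^2)$ is not focal as a covector at $\ell'$;
\item[(ii)] $\ell'=\ell$ and $x\ne y_\pm$.
\end{enumerate}
Then $K(x)$ has an expansion whose involution fixes $x$ and all the elements of $K$ fixed by $\tau$. Property {\rm(i)} persists.
\end{lm}

\begin{proof}
We may assume that $K$ is the fraction field of $R$. Order of vanishing at the origin defines an absolute value on $K$, trivial on $k$. Extend it to $K(x)$, and embed this field in a complete algebraically closed valued field $\Omega$. The series in $R$ converge on the open unit polydisc over $\Omega$, and the given data form one point of that polydisc.

Let $p$ be the base point of $x$, in homogeneous coordinates of norm one. Write $\ell'=p\wedge q$, where $q$ lies in a fixed affine hyperplane chart, defined over $k$, that avoids the reduction of $p$. Rotate the line about $p$ by putting $\ell'_s=p\wedge(q+se)$ for $|s|<1$, with $e$ defined over $k$. Along this family the coordinates become power series $h(s),u(s)$ with coefficients of norm at most one, and $|h(0)|<1$.

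For a suitable $e$, the function $h$ has a simple zero $s_0$ in the disc. In case (i) we can make $|h'(0)|=1$, and this gives the zero. In case (ii) choose the plane of rotation transversal, after reduction, to the germ carrying $y_\pm$. It cuts the germ in a curve of non-zero curvature, and the zeros of $h$ are the tangents from $p$ to this curve. There is either one simple zero, or there are two zeros. In the latter case they merge only if $p$ lies on the curve. By (F3) that would mean $x=y_\pm$.

Let $\mathcal O$ be the ring of series converging in the disc. Then $\mathcal O[w]/(w^2-h)$ is a domain. It embeds both in its completion at the given point $s=0$ and in its completion at $s_0$.

Let $f$ be a polynomial over $R$ in the coordinates of $x$. Substitute $w$ and $u(s)$ in it, keeping $x$ fixed, to get an element $\hat f$ of this domain. The derivation of $K(x)$ that rotates $\ell'$ about $p$ kills the coordinates of $x$. So at $s=0$, $\hat f$ is the Taylor series of $f\in K(x)$ along this derivation. Therefore $\hat f=0$ if and only if $f=0$ in $K(x)$.

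Now start from $\ell'_{s_0}$, and let both the point on the germ $x$ and the direction of the line vary formally. Since the zero is simple, $h$ can be taken as one of the coordinates of this family. Adjoining $w=\sqrt h$, we get a homomorphism $f\mapsto\psi(f)\in\Omega[[w,u']]$ compatible with derivations. The restriction of $\psi(f)$ to the rotating family is $\hat f$. Applying the previous paragraph to all derivatives of $f$, we see that $\psi(f)=0$ if and only if $f=0$ in $K(x)$.

Thus $\psi$ embeds $K(x)$. It commutes with $\tau$ on $K$, and it maps the coordinates of $x$ into $\Omega[[w^2,u']]$.

Finally, move the base point to the generic point of $\{w=0\}$. There the line is transversal to $x$. Indeed, a function of the line that vanishes on all tangent lines of $x$ vanishes doubly in our coordinates, whereas $h$ vanishes simply. So $(w^2,u')$ are coordinates for the lines of $L$. The new base point specializes to the old one, so (i) persists.
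\end{proof}

We shall also need a standard fact on fields of definition. Suppose that a tuple $z$ of mirrors depends algebraically on $y$ over $L$. Then
\begin{equation}\label{definition}
\text{some }c\in L(y)\setminus L\text{ lies in }L(z_1,\dots,z_N),
\end{equation}
where the $z_i$ are conjugates of $z$ over $L(y)$. Indeed, consider the polynomials of bounded degree, in finitely many variables, that vanish on all these conjugates. Finitely many conjugates suffice to define this space. So its reduced echelon basis has coefficients in both fields. For a large enough bound these coefficients do not all lie in $L$.

\begin{prp}\label{independence}
Let $y$ be a mirror of transcendental type $J$ on $\ell$, free over $L$.
\begin{enumerate}
\item[(i)] Every other mirror on $\ell$ is independent of $y$ over $L$.
\item[(ii)] Suppose that $y$ depends over $L$ on finitely many mirrors on a line $\ell'$ of $L$. Then, for every generic germ $A$ of $J$ tangent to $\ell$, the conormal of $G_A$ is focal as a covector at $\ell'$.
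\end{enumerate}
\end{prp}

\begin{proof}
We may assume that $L$ is algebraically closed and $y=y_+$. If either claim fails, take $c$ and $z_1,\dots,z_N$ as in \eqref{definition}. In case (i) the $z_i$ differ from $y_+$, and also from $y_-$, since they depend on $y_+$.

Apply Lemma \ref{rotation} to the mirrors in $z_1,\dots,z_N$ one after another. We obtain an expansion in which $\tau c=c$. Then $c\in L(y_+)\cap L(y_-)=L$, a contradiction.
\end{proof}

\begin{lm}\label{bitangent}
Let $J$ be a transcendental type and $J'$ any type of the chain. There is a bitangent pair $A,M$ of germs that are generic points of $J$ and $J'$, respectively.
\end{lm}

\begin{proof}
If $J'$ is algebraic, use parts (ii) and (iii) of Lemma \ref{crossing}. Otherwise take a generic line $\ell$, and generic germs of the two types tangent to $\ell$ and independent over $\C(\ell)$. Let $(y,\omega)$ and $(x,T)$ be their points and hyperplanes. The line is asymptotic for neither germ. We must arrange that $x\ne y$ and $T\ne\omega$.

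Suppose that $x=y$. By independence this point is algebraic over $\C(\ell)$. It is generic in $\C^d$, so $\ell$ has transcendence degree $d-2$ over it. The locus of $\ell$ over the algebraic closure of $\C(y)$ is then both the pencil $(y,\omega)$ and the pencil $(x,T)$. Hence $T=\omega$, and this hyperplane is an algebraic function of $x$. By duality the assumption $T=\omega$ leads to the same conclusion.

In this situation the germs of $J'$ are leaves of a possibly multivalued algebraic hyperplane field. If the coincidence occurred for every choice of the second germ, a generic line would touch this field at only one point. But the leaves are twisted, and a generic line close to one with contact of order three touches the field at two points.
\end{proof}

\begin{proof}[Proof of the Theorem when $x_1$ is transcendental]
If $x_m$ is algebraic, then $K_{1,m}$ is algebraic over $L=K_{1,m-1}$, and we use induction. If $m=2$ and $x_2$ is transcendental, we use (F3). So let $m\ge3$, and let both $y=x_1$ and $z=x_m$ be transcendental. Each is free over $L$. We assume that they are dependent over $L$, and derive a contradiction.

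Take $c$ and $z_1,\dots,z_N$ as in \eqref{definition}. A conjugate $y'$ of $y$ over $L(z_1,\dots,z_N)$ has $c\in L(y')$, so it depends on $y$. By Proposition \ref{independence}(i), $y'=y$. Hence
\begin{equation}\label{rational}
y\in L(z_1,\dots,z_N).
\end{equation}
By symmetry, $z$ lies in a field generated over $L$ by finitely many mirrors on $\ell_1$.

Let $x_2,\dots,x_{n+1}$ be the second syllable. Take another path of the same type and length from $\ell_{n+1}$, ending at a line $\tilde\ell_1$. For an algebraic type it is arbitrary. For a transcendental type we take it free over everything considered so far. Let $\tilde L$ be generated by $L$ and this path. Then $y$ is free over $\tilde L$.

By $(*)$, the two paths are conjugate over each field $K_{n+1,m-1}(z_i)$. So each $z_i$ lies in a field generated over $\tilde L$ by mirrors on $\tilde\ell_1$. By \eqref{rational}, so does $y$.

Now apply Proposition \ref{independence}(ii). The path of length $2n$ from $\ell_1$ to $\tilde\ell_1$ carries the conormal of $G_A$ to a focal covector, for every generic germ $A$ of the type of $y$ tangent to $\ell_1$. This is a closed condition. By $(*)$ and (F3), it therefore holds for every regular path of this type and length issued from a generic line, and for every germ $A$ of the type of $y$ tangent to that line.

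We continue this relation to a grazing collision. Take the bitangent pair $A,M$ of Lemma \ref{bitangent}, where $M$ has the type of $x_2$. Let $D\subset\tilde X$ be the preimage of $G_A$. The generic line of $G_A$ is generic in $X$, and $r^{2n}$ is a regular path along it. So $D$ and $r^{2n}D$ both project to focal hypersurfaces. By Lemmas \ref{fold} and \ref{caustic}, $A$ is a quadric. But $A$ is twisted. This contradiction completes the induction.
\end{proof}

\section{Proof of Ivrii's conjecture \\ for all analytic domains}

\begin{cor}\label{ivrii}
Let $\Omega\subset\R^d$, $d\ge3$, be a bounded domain. Assume one of the following:
\begin{enumerate}
\item[(1)] $\partial\Omega$ is real-analytic;
\item[(2)] $\partial\Omega$ is piecewise $C^\infty$, and at almost every point it is twisted or has $\II=0$.
\end{enumerate}
Then the periodic billiard trajectories in $\Omega$ have measure zero.
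\end{cor}

\begin{proof}
Trajectories that meet an edge or have a tangency form a null set. Suppose that the fixed points of the $k$-th iterate of the billiard map have positive measure, and choose a density point of this set. A smooth function is flat at every density point of its zero set. So the Taylor series of the $k$-th iterate at this point is the identity.

The differential of the length of $k$ links is the change of the canonical one-form under this iterate. Hence the Taylor series of the length is a constant $\Lambda>0$. On formal parametrized lines, the $k$ reflections therefore compose to the shift
\begin{equation}\label{shift}
(a,b)\longmapsto(a-\Lambda b,\,b).
\end{equation}

In case (2) we may choose the orbit so that each reflection point is twisted or is a density point of $\{\II=0\}$. At a point of the second kind the Taylor series of the boundary is a hyperplane. Unfolding these hyperplanes gives a chain satisfying (a). Its composite is \eqref{shift} followed by an isometry $g$. The chain is reduced, since consecutive reflection points are at a positive distance. It is not empty, since no isometry undoes \eqref{shift} for all $b$.

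In case (1), each boundary component has an open set on which $\II$ is definite. There a common factor of $\II$ and $\III$ forces $\II$ to divide $\III$. By the Pick--Berwald theorem \cite[Ch.~II, \S4]{NS}, a curved hypersurface with this property on an open set is a quadric. So each component is an ellipsoid or is twisted off a proper analytic subset. Thus the chain satisfies (b), and we put $g=\mathrm{id}$.

To reduce this chain we use the classical double reflection theorem; see \cite{DR}. Let $x_1,x_2$ be points of two confocal quadrics. In the one-parameter linear family spanned by their tangent hyperplanes, take the second tangent hyperplane of each quadric, with points of contact $x_1',x_2'$. The theorem says that the quadrilateral $x_1x_2x_1'x_2'$ obeys the reflection law at all four vertices. So two consecutive reflections in different confocal ellipsoids can be exchanged without changing the final line.

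The exchange does not change the parametrization either. Both composites preserve the contact form, so they differ by a constant shift $\theta$. The quadrilateral depends rationally on $(x_1,x_2)$, so $\theta$ is a rational function of $(x_1,x_2)$ times $\la x_1-x_2,x_1-x_2\ra^{1/2}$. The radicand vanishes simply at the generic isotropic chord, so it is not a square. Hence $\theta=0$.

By such exchanges, and by cancelling repeated mirrors, we reach a reduced chain with the same composite \eqref{shift}. It is not empty, because $\Lambda\ne0$.

In both cases we now have a reduced chain with $m\ge1$ and $\ell_0=g^{-1}\ell_m$. Suppose that $x_1$ is twisted. Then the point $x_1=\ell_0\cap\ell_1$ is defined over $K_{1,m}$. But by the Theorem it is either transcendental over this field or has at least two conjugates, since a twisted algebraic hypersurface has degree at least three.

Suppose instead that the first syllable consists of $n$ reflections in an ellipsoid. By the Theorem the two paths of length $n$ from $\ell_n$ are conjugate over $K_{n,m}$. This field contains $\ell_0$, so both paths end at $\ell_0$. This is false for nearly tangent lines, which the two paths move in opposite directions along the ellipsoid.
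\end{proof}

In case (1) the proof used only that the return map is the identity to infinite order at one orbit. So analytic domains in dimension $d\ge3$ have no absolutely periodic orbits with transversal reflections, as conjectured by Safarov and Vassiliev \cite{SV}.

Finally, Ivrii's theorem \cite{Ivr} gives the following formula for a bounded $C^\infty$ domain whose periodic trajectories have measure zero. The number of eigenvalues of the Laplacian not exceeding $\lambda^2$ is
\[
\frac{\omega_d\,|\Omega|}{(2\pi)^d}\,\lambda^d\mp\frac{\omega_{d-1}\,|\partial\Omega|}{4(2\pi)^{d-1}}\,\lambda^{d-1}+o(\lambda^{d-1}).
\]
Here $\omega_j$ is the volume of the unit ball of $\R^j$, the upper sign belongs to the Dirichlet problem, and the lower sign to the Neumann problem. By Corollary \ref{ivrii}, Weyl's conjecture holds for every bounded domain in $\R^d$, $d\ge3$, with real-analytic boundary, and for every $C^\infty$ domain satisfying (2).

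\end{document}
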